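\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathpazo}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\SDP}{\mathrm{SDP}}
\newcommand{\sdp}{\mathrm{sdp}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\GW}{\alpha_{\mathrm{GW}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{Approximating Every Max-CSP in Polynomial Time\\ with a Constant Privacy Budget}
\author{Claude}
\date{Autonomous unpublished manuscript}

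\begin{document}
\maketitle

\begin{abstract}
We ask how well Max-CSPs can be approximated in polynomial time under $\eps$-differential privacy when $\eps$ is a constant. Known efficient algorithms either assume structure in the instance or lose an additive term of order at least $n\log n$. Even for Max-Cut, none was known to beat a random assignment by a constant on all graphs.

For every constraint language $\Gamma$ we give a polynomial-time, purely private algorithm with ratio $\alpha_\Gamma-O(\eps^{-1/16})$ on \emph{every} instance, with no additive loss. Here $\alpha_\Gamma$ is the ratio of the basic semidefinite relaxation, which under the Unique Games Conjecture is optimal even without privacy. For $\eps\le1$ we beat the random-assignment ratio $\mu$ by $\Omega(\eps)$ whenever $\alpha_\Gamma>\mu$. Thus any CSP that can be approximated nontrivially in polynomial time can, under the same conjecture, be approximated nontrivially at every positive privacy budget. Both results rest on a private method for semidefinite programming whose additive error is $O(n/\eps)$. This is optimal, and it is below the $\Omega(n\log n)$ barrier for private synthetic graphs.
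\end{abstract}

\section{Introduction}\label{sec:intro}

An instance of a maximum constraint satisfaction problem (Max-CSP) has $n$ variables with values in $[q]$ and $m$ constraints. Each constraint applies a predicate from a fixed finite set $\Gamma$ to at most $k$ variables, and the goal is to satisfy as many as possible. An algorithm has \emph{ratio} $r$ if on every instance it satisfies at least $r\cdot\OPT$ constraints in expectation. A uniformly random assignment has a ratio $\mu$ that depends only on $\Gamma$; for Max-Cut, $\mu=1/2$. Semidefinite programming often does better. Goemans and Williamson~\cite{GW95} obtained $\GW\approx0.878$ for Max-Cut. Raghavendra~\cite{Rag08} showed that, under the Unique Games Conjecture (UGC), the best polynomial-time ratio for every $\Gamma$ is the ratio $\alpha_\Gamma$ of one canonical relaxation, the \emph{basic SDP}.

When the constraints describe people, as the edges of a social network do, the output should not reveal them. An algorithm is \emph{$\eps$-differentially private} ($\eps$-DP)~\cite{DMNS06} if adding or removing one constraint changes the probability of each output by a factor of at most $e^\eps$. Dharangutte, Liu, Manurangsi, Rafiey, Vajanopath and Zou~\cite{DLM26} began the general study of Max-CSPs in this model. They observed that the exponential mechanism~\cite{MT07} has ratio $1-O(1/\eps)$, proved an upper bound of $\mu+O(\eps)$, and matched or nearly matched that bound for several problems. These algorithms take exponential time. Their polynomial-time algorithms apply to triangle-free instances, and the advantage over $\mu$ decays like $1/\sqrt D$ in the maximum degree $D$. They asked whether problems such as Max-Cut admit efficient private algorithms that beat $\mu$.

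The strongest efficient results for Max-Cut on general graphs go through a private synthetic graph that preserves all cuts. They give a cut of value $(\GW-\eta)\OPT$ minus an additive term, under approximate privacy. For constant $\eps$ and $\eta$, this term has fallen from $n^{5/4+o(1)}$~\cite{ACD25} to $n^{13/12+o(1)}$~\cite{FLP26}, then to $O(n\log^7n)$~\cite{EKK26}, and then to $O(n\log n)$~\cite{LM26}. Such bounds say nothing about a graph with $O(n)$ edges, so they give no approximation ratio. This route cannot be pushed further: Liu and Meng~\cite{LM26} proved that private synthetic graphs need additive error $\Omega(n\log n)$, whatever the running time. Other efficient algorithms use spectral assumptions on the graph, such as bounded threshold rank~\cite{dN25,PPS26}. To our knowledge, the following question has remained open even for Max-Cut, and even with $1/2+\Omega(1)$ in place of $\GW$.

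\begin{quote}
\emph{Can a polynomial-time algorithm with a constant privacy budget approach the best non-private approximation ratio on all instances?}
\end{quote}

\subsection{Our Contributions}

We answer yes, for every Max-CSP, under pure differential privacy. Table~\ref{tab:summary} compares our results with earlier ones. They all follow from one theorem, in which $n_\Phi$ is the number of variables that occur in some constraint of the instance $\Phi$.

\begin{theorem}[Section~\ref{sec:csp}]\label{thm:main}
Fix $\Gamma$ and $\eta\in(0,1]$. For every $\eps>0$ there is an $\eps$-DP algorithm, running in time polynomial in $n$, $m$, $\eps$ and $1/\eps$, whose output $x$ satisfies on every instance $\Phi$
\[
\E[\val_\Phi(x)]\ \ge\ \alpha_\Gamma\cdot\OPT(\Phi)-\eta m-O\!\left(\eta^{-15}\,\frac{n_\Phi}{\eps}\right).
\]
The hidden constant depends only on $k$ and $q$.
\end{theorem}

\subsubsection{Low-Privacy Regime}

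We always have $n_\Phi\le km$ and $\OPT\ge\mu m$. The error in Theorem~\ref{thm:main} can therefore be absorbed into the ratio, which would be impossible with any extra factor growing with $n$. Taking $\eta=\eps^{-1/16}$ gives the following.

\begin{corollary}\label{cor:low}
For every $\Gamma$ and every fixed $\eps\ge1$, there is a polynomial-time $\eps$-DP algorithm with ratio $\alpha_\Gamma-O(\eps^{-1/16})$. In particular, for some absolute constant $\eps$, Max-Cut has a polynomial-time $\eps$-DP algorithm with ratio $0.878$ on all graphs.
\end{corollary}

\subsubsection{High-Privacy Regime}

Every positive budget is enough to beat the random assignment, with no assumption on degrees, triangles or density.

\begin{theorem}[Section~\ref{sec:high}]\label{thm:high}
Suppose $\alpha_\Gamma>\mu$. There is a constant $c>0$ such that, for every $\eps\in(0,1]$, an $\eps$-DP algorithm achieves ratio $\mu+c\eps$ in time polynomial in $n$, $m$ and $1/\eps$.
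\end{theorem}

Under the UGC, the condition $\alpha_\Gamma>\mu$ describes exactly the languages for which any polynomial-time algorithm beats $\mu$ by a constant. So Theorem~\ref{thm:high} answers the efficiency question of~\cite{DLM26} for all of them.

\subsubsection{A Dichotomy}

Together with known upper bounds, these results give a classification. Call $\Gamma$ \emph{negation-closed} if it consists of one nonconstant Boolean predicate with all patterns of negated inputs.

\begin{corollary}[Section~\ref{sec:hardness}]\label{cor:dich}
Assume the UGC and $\mathrm{NP}\not\subseteq\mathrm{BPP}$. Let $\Gamma$ be negation-closed or Max-Cut, and let $r(\eps)$ be the supremum of the ratios of polynomial-time $\eps$-DP algorithms. If $\alpha_\Gamma=\mu$, then $r(\eps)=\mu$ for all $\eps$. Otherwise
\[
r(\eps)=\mu+\Theta(\eps)\quad(0<\eps\le1),\qquad\quad
\alpha_\Gamma-O(\eps^{-1/16})\le r(\eps)\le\alpha_\Gamma\quad(\eps\ge1).
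\]
\end{corollary}

Proofs of the UGC, and of the NP-hardness of beating $\GW$, have recently been announced~\cite{Ope26a,Ope26b}. None of our algorithmic results depends on them. We have not optimized the exponents $15$ and $1/16$. As in~\cite{RS09}, the running time includes a factor doubly exponential in a power of $1/\eta$.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|l|l|}
\hline
Source & Instances & Privacy & Ratio & Additive loss\\
\hline
\cite{DLM26} & triangle-free CSP, degree $\le D$ & pure & $\mu+\Omega(\eps/\sqrt D)$ & none\\
\cite{EKK26} & Max-Cut & approximate & $\GW-\eta$ & $O(n\log^7n)$\\
\cite{LM26} with \cite{GW95} & Max-Cut & approximate & $\GW-\eta$ & $O(n\log n)$\\
\hline
Theorem~\ref{thm:main} & every CSP & pure & $\alpha_\Gamma-\eta$ & $O(n/\eps)$\\
Corollary~\ref{cor:low} & every CSP & pure & $\alpha_\Gamma-O(\eps^{-1/16})$ & none\\
Theorem~\ref{thm:high} & every CSP with $\alpha_\Gamma>\mu$ & pure & $\mu+\Omega(\eps)$ & none\\
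\hline
\end{tabular}
\caption{Polynomial-time private algorithms, for fixed $\eta$. The rows with approximate privacy have constant $\eps$ and $\delta=n^{-10}$.}
\label{tab:summary}
\end{table}

\section{Technical Overview}\label{sec:overview}

This section is informal. The core task is the following. We are given a private symmetric matrix $B$. We want a random vector $x$ with \emph{bounded} entries such that $\E[x^\top Bx]$ is nearly the maximum of $\ip BX$ over positive semidefinite $X$ with unit diagonal. A constant number of such vectors will suffice for any CSP.

\subsection{An Unbounded Solution from a Random Dual}

A dual solution is a vector $D$ with $M=\diag(D)-B\succ0$. We sample $D$ with density proportional to $\exp(-\sum_iD_i-\tr M^{-1})$, ignoring some degree weights for now. Let $z$ be a random sign vector and put $s=M^{-1}z$. Integration by parts shows that $\E[s_i^2]=1$ for each $i$ and that $\E[s^\top Bs]$ is nearly optimal. We never release $D$. When $B$ changes by one constraint, a small shift of $D$ couples the two distributions so that $M$ changes only in a few entries.

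It remains to solve the linear system $Ms=z$ privately. The difficulty is that $s$ is unbounded. Changing the entry $M_{ij}$ changes the associated quadratic form by a multiple of $s_is_j$, so pure privacy forces us to work inside a box $[-R,R]^n$, at a cost proportional to $R^2$. A box that contains all of $s$ has a radius growing with $n$. A constant box cuts off a small constant fraction of the coordinates. This is enough to destroy the solution, because the useful part of $s$ lies along eigenvectors of $M$ whose eigenvalues may be as small as $n^{-1/2}$.

\subsection{Solving the System with a Constant Budget}

We release a sequence $y_J,y_{J-1},\dots,y_0$ of estimates of $s$, where $J$ is logarithmic and $y_j$ has noise of order $4^j$ per coordinate. To produce $y_j$, we add to the quadratic form a proximal term of strength about $8^{-j}$, centered at the public vector $y_{j+1}$. This term is weak enough that the noise in $y_{j+1}$ is averaged away. It is also strong enough that a box of radius about $2^{j/4}$ does almost no damage.

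The key choice is to run the exponential mechanism on the \emph{Moreau envelope} of the box-constrained problem. The released point is then a hidden point of the box plus noise, and the noise is added outside the box. So the box only has to contain the denoised vector, however large the noise is. Large noise in turn lets us use an inverse temperature of order $2^{-j}$. Stage $j$ costs $2^{-j}\cdot2^{j/2}$ in privacy, and these costs have a bounded sum.

Several ingredients have precedents. Regularized SDPs were used for private cut release in~\cite{EKKL20,EKK26,LM26}, with a log-determinant regularizer and Gaussian samples. The barrier $\tr M^{-1}$ comes from spectral sparsification~\cite{BSS12,ALO15}. Exponential mechanisms with convex scores appear in~\cite{BST14,HKM22}, and sequences of increasingly accurate private estimates appear in~\cite{FKT20,GTU22}. What is new here is the hidden random dual, and the envelope cascade that makes its ill-conditioned linear system solvable with a constant budget.

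\subsection{From Quadratic Forms to CSPs}

We enforce the local constraints of the basic SDP by online gradient descent~\cite{Zin03} on their multipliers, in the primal--dual style of~\cite{AK07}. The multiplier of a constraint depends only on that constraint and on vectors already released, so each round has bounded sensitivity. After constantly many rounds, every variable has a public description of constant size. Following Raghavendra and Steurer~\cite{RS09}, we merge variables with equal descriptions and solve the resulting constant-size instance, here by the exponential mechanism.

For small $\eps$, Theorem~\ref{thm:main} is useful only on variables of degree $\gg1/\eps$. If the other variables have a significant effect on the objective, a local rule in the spirit of~\cite{Has00,BMO15,DLM26} gains $\Omega(\eps m)$. If they do not, we can merge them into a few dummy variables.

\section{Preliminaries}

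For a matrix $B$ we write $\|B\|_1=\sum_{i,j}|B_{ij}|$, and $B[I]$ is its principal submatrix on $I$. For vectors, $\|\cdot\|$ is the Euclidean norm. A real random variable $Z$ is \emph{$v$-sub-Gaussian} if $\E e^{tZ}\le e^{vt^2/2}$ for all $t\in\R$. In that case $\E Z^2\le v$, and $\E|Z|^p=O(v^{p/2})$ for each fixed $p$.

\subsection{Constraint Satisfaction and the Basic SDP}

Let $q\ge2$. A language $\Gamma$ is a set of predicates $P:[q]^r\to\{0,1\}$ with $1\le r\le k$, none identically zero. An instance $\Phi$ on the public variable set $[n]$ is a multiset of $m$ constraints $C=(P_C,S_C)$, where $P_C\in\Gamma$ and $S_C$ is a tuple of distinct variables. We write $\val_\Phi(x)$ for the number of constraints satisfied by $x\in[q]^n$, and $\OPT(\Phi)$ for its maximum. Let $\mu\ge q^{-k}$ be the least probability with which a predicate of $\Gamma$ accepts a uniform input. Then $\OPT(\Phi)\ge\mu m$.

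Let $I=\{0\}\cup([n]\times[q-1])$. Encode an assignment $x$ by $\chi(x)\in\{\pm1\}^I$, where $\chi_0=1$, and $\chi_{v,b}=1$ exactly when $x_v=b$. For a constraint $C$, let $I_C=\{0\}\cup(S_C\times[q-1])$, so that $|I_C|\le kq$. A local assignment $a\in[q]^{S_C}$ determines $\chi(a)\in\{\pm1\}^{I_C}$. For a distribution $\nu$ on local assignments, let $Y(\nu)=\E_{a\sim\nu}[\chi(a)\chi(a)^\top]$. The basic SDP is
\[
\SDP(\Phi)=\max\Big\{\sum_C\E_{\nu_C}[P_C]\ :\ X\succeq0,\ X_{ii}=1\text{ for all }i\in I,\ X[I_C]=Y(\nu_C)\text{ for all }C\Big\}.
\]
Up to an affine change of coordinates, this is the relaxation of~\cite{Rag08,RS09}. Define $\alpha_\Gamma=\inf_\Phi\OPT(\Phi)/\SDP(\Phi)$ over nonempty instances. We have $\SDP\ge\OPT$ and $\mu\le\alpha_\Gamma\le1$. For Max-Cut, hyperplane rounding~\cite{GW95} gives $\alpha_\Gamma\ge\GW>0.878$.

\subsection{Differential Privacy}

Two instances are neighbors if one is obtained from the other by adding a constraint. We use post-processing, adaptive composition, group privacy and the Laplace mechanism in their standard forms~\cite{DR14}. We also use the exponential mechanism.

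\begin{lemma}[\cite{MT07}]\label{lem:em}
Let each element of a finite set $\mathcal H$ have a score that changes by at most one between neighbors. Sampling with probability proportional to $\exp(\eps\cdot\mathrm{score}/2)$ is $\eps$-DP, and the expected score is within $2(\ln|\mathcal H|+1)/\eps$ of the maximum.
\end{lemma}

We first analyze our algorithms with exact sampling. Section~\ref{sec:impl} implements them in polynomial time while keeping pure privacy.

\section{Private Optimization of a Quadratic Form}\label{sec:quad}

For a symmetric $N\times N$ matrix $B$, let $n(B)$ be its number of nonzero rows, and let
\[
\sdp(B)=\max\{\ip BX: X\succeq0,\ X_{ii}=1\text{ for all }i\}.
\]
Hidden constants in this section are absolute.

\begin{theorem}\label{thm:quad}
Let $\eta\in(0,1]$ and $\eps>0$. Algorithm~\ref{alg:quad} outputs a vector $x$ whose entries are multiples of $\eta$ in $[-\eta^{-1/4},\eta^{-1/4}]$. For any symmetric $B$ and $B'$, the probabilities of each output differ by a factor of at most $e^{\eps\|B-B'\|_1}$. Moreover,
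\[
\E[x^\top Bx]\ \ge\ \sdp(B)-O(\eta)\|B\|_1-O(\eta^{-4})\,n(B)/\eps .
\]
\end{theorem}

Stage $j\ge0$ of the algorithm uses the following noise level, inverse temperature, proximal strength and radius:
\[
\sigma_j=\eta4^j,\qquad\beta_j=\eta^{-2}2^{-j},\qquad\rho_j=8^{-(j+1)},\qquad R_j=(2^j/\eta)^{1/4}.
\]
With $\kappa_j=\eta2^{-j}$, these satisfy
\begin{equation}\label{eq:params}
\frac1{\beta_j\sigma_j}=\kappa_j,\qquad\rho_j\sigma_{j+1}=\kappa_{j+1},\qquad\sum_{j\ge0}\beta_jR_j^2\le4\eta^{-5/2}.
\end{equation}

\begin{algorithm}[ht]
\caption{Private optimization of a quadratic form}\label{alg:quad}
\textbf{Input:} A symmetric matrix $B\in\R^{N\times N}$, accuracy $\eta$, privacy parameter $\eps$.
\begin{enumerate}[leftmargin=*,itemsep=2pt]
\item \textbf{(Scaling).} Replace $B$ by $(\eps\eta^{5/2}/11)B$. Let $d_i=\sum_j|B_{ij}|$.
\item \textbf{(Weights).} Let $w_i=1+\max\{0,\lceil d_i+\mathrm{Lap}(1)\rceil\}$, with independent noise, and let $W=\diag(w)$. Let $J\ge0$ be the least integer with $\rho_J^2\sum_iw_i\le\eta^2$.
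\item \textbf{(Hidden dual).} For $D\in\R^N$ write $M=\diag(D)-B$ and $A=W^{-1/2}MW^{-1/2}$. Sample $D$ from $\{D:M\succ0\}$ with density proportional to $e^{-F_B(D)}$, where
\[F_B(D)=\sum_iD_i+\tr A^{-1}.\]
\item \textbf{(Cascade).} Draw $z\in\{\pm1\}^N$ uniformly and set $y_{J+1}=0$. For $j=J,\dots,0$, let $\cK_j=\{u:|u_i|\le R_j\sqrt{w_i}\text{ for all }i\}$ and
\begin{align*}
Q_j(u)&=\tfrac12u^\top Au-\ip zu+\tfrac{\rho_j}2\|u-y_{j+1}\|^2,\\
\Psi_j(y)&=\min_{u\in\cK_j}\Big\{\beta_jQ_j(u)+\tfrac1{2\sigma_j^2}\|y-u\|^2\Big\},
\end{align*}
and sample $y_j\in\R^N$ with density proportional to $e^{-\Psi_j}$.
\item \textbf{(Output).} Clip $y_{0,i}/\sqrt{w_i}$ to $[-R_0,R_0]$ and round it toward zero to a multiple $x_i$ of $\eta$. Return $x$.
\end{enumerate}
\end{algorithm}

The density in Step 3 is integrable, because $D_i>B_{ii}$ on its support and $F_B(D)\ge\sum_iD_i$. For the rest of the section, $B$ denotes the matrix \emph{after} scaling.

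\subsection{Privacy}

\begin{lemma}\label{lem:priv}
Let $\delta=\|B-B'\|_1$. The probability of any output under $B'$ is at least $\exp(-11\eta^{-5/2}\delta)$ times its probability under $B$.
\end{lemma}

\begin{proof}
The vectors $d$ and $d'$ differ by at most $\delta$ in $\ell_1$, so the probabilities of any $w$ differ by a factor of at most $e^\delta$. Fix $w$, and hence $J$, and fix $z$.

Let $h_i=\sum_j|B'_{ij}-B_{ij}|$, so that $\sum_ih_i=\delta$. Pair the dual $D$ for $B$ with the dual $D'=D+h$ for $B'$. The matrix $M'-M=\diag(h)-(B'-B)$ is diagonally dominant with nonnegative diagonal. Therefore
\[
M'\succeq M\qquad\text{and}\qquad\|M'-M\|_1\le2\delta .
\]
So $D'$ is feasible whenever $D$ is, and $F_{B'}(D')\le F_B(D)+\delta$. Integrating shows that the normalizing constants satisfy $Z_{B'}\ge e^{-\delta}Z_B$. Exchanging $B$ and $B'$ gives $Z_{B'}\le e^\delta Z_B$. Hence the density of $D'$ under $B'$ is at least $e^{-2\delta}$ times the density of $D$ under $B$.

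Now fix $D$ and $y_{j+1}$. For $u\in\cK_j$, the entries of $W^{-1/2}u$ are at most $R_j$ in absolute value, so $|u^\top(A'-A)u|\le2\delta R_j^2$. Thus $|\Psi_j'-\Psi_j|\le\delta\beta_jR_j^2$ everywhere, and the two conditional densities of $y_j$ differ by a factor of at most $\exp(2\delta\beta_jR_j^2)$.

Multiply these bounds and integrate over $D$, noting that $D\mapsto D+h$ is injective and preserves Lebesgue measure. By \eqref{eq:params}, the total exponent is at most $(3+8\eta^{-5/2})\delta\le11\eta^{-5/2}\delta$.
\end{proof}

\subsection{Utility}

We first dispose of the zero rows of $B$. Given $w$, the functions $F_B$ and $\Psi_j$ split into sums over the zero rows and the other rows, and $\cK_j$ is a product. The other rows therefore evolve exactly as if the zero rows were absent, except that $J$ may be larger. We will use only the inequality $\rho_J^2\sum_iw_i\le\eta^2$, which survives the deletion of rows. So we may assume $N=n(B)$.

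In the next three lemmas, $w$ is fixed. Define
\[
s=A^{-1}z,\qquad g=W^{-1/2}s,\qquad X=M^{-1}WM^{-1}.
\]
Then $\E_z[gg^\top]=X$ and $(A^{-2})_{ii}=w_iX_{ii}$. We show that $g$ is a nearly optimal solution, and then that the cascade tracks it.

\begin{lemma}[The random dual]\label{lem:dual}
For every $i$:
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item $\E X_{ii}=1$, and $\E X_{ii}^{\,p}=O(1)$ for each fixed real $p$;
\item $\E D_i^2=O((d_i+w_i)^2)$.
\end{enumerate}
Moreover, $\E\ip BX\ge\sdp(B)-N-\sum_i\sqrt{w_i}$.
\end{lemma}

\begin{proof}
Condition on all coordinates of $D$ other than $D_i$. Let $M_{-i}$ be $M$ without row and column $i$, and let $t$ be its Schur complement in $M$. Then $t$ equals $D_i$ minus a constant, and $M\succ0$ exactly when $t>0$. The block inverse formula gives
\[
M^{-1}=(M_{-i}^{-1}\oplus0)+vv^\top/t,
\]
where $v_i=1$ and $v$ does not depend on $D_i$. Put $a=v^\top Wv\ge w_i\ge1$. Since $\tr A^{-1}=\tr(WM^{-1})$, we get
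\begin{equation}\label{eq:schur}
F_B=t+\frac at+\text{const},\qquad X_{ii}=\frac a{t^2},\qquad w_i(M^{-1})_{ii}=\frac{w_i}t\le\sqrt{w_iX_{ii}}.
\end{equation}
In particular $\partial F_B/\partial D_i=1-X_{ii}$. The density vanishes faster than any power at $t=0$ and at $t=\infty$. Integration by parts gives, conditionally,
\begin{equation}\label{eq:ibp}
\E[1-X_{ii}]=0,\qquad\E[D_i(1-X_{ii})]=1.
\end{equation}

The variable $\theta=t/\sqrt a=X_{ii}^{-1/2}$ has density proportional to $e^{-\sqrt a\,\varphi}$, where $\varphi=\theta+1/\theta$. The derivative of $\E e^{\varphi/2}$ with respect to $\sqrt a$ is $-\mathrm{Cov}(e^{\varphi/2},\varphi)\le0$. So $\E e^{\varphi/2}$ is at most its value at $a=1$, which is finite. This proves (a).

The $(i,i)$ entry of the identity $MX=WM^{-1}$ reads
\begin{equation}\label{eq:kkt}
D_iX_{ii}=\sum_jB_{ij}X_{ji}+w_i(M^{-1})_{ii}.
\end{equation}
By \eqref{eq:schur} and $|X_{ji}|\le\sqrt{X_{ii}X_{jj}}$, it follows that
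\[
|D_i|\le\sum_j|B_{ij}|\sqrt{X_{jj}/X_{ii}}+\sqrt{w_i/X_{ii}}.
\]
Now (b) follows from (a) and the Minkowski and Cauchy--Schwarz inequalities. In particular, \eqref{eq:ibp} also holds unconditionally.

Finally, sum \eqref{eq:kkt} over $i$. Using \eqref{eq:schur}, \eqref{eq:ibp} and $\E\sqrt{X_{ii}}\le1$, we obtain
\[
\E\ip BX\ge\sum_i\big(\E D_i-1-\sqrt{w_i}\big).
\]
Since $\diag(D)\succeq B$, we have $\sum_iD_i\ge\sdp(B)$.
\end{proof}

Let $\hat u_j$ be the minimizer in the definition of $\Psi_j(y_j)$, and define $\xi_j$ by
\[
y_j=\hat u_j+\sigma_j\xi_j .
\]
Set $\hat u_{J+1}=\xi_{J+1}=0$. The next lemma says that $\xi_j$ behaves like standard Gaussian noise, in spite of the box. It is an instance of the known fact that the score of a log-smooth density is sub-Gaussian (see, e.g.,~\cite{AC24}). We include the short proof.

\begin{lemma}\label{lem:score}
Conditioned on $w,D,z,y_J,\dots,y_{j+1}$, we have $\E e^{\ip a{\xi_j}}\le e^{\|a\|^2/2}$ for all $a\in\R^N$.
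\end{lemma}

\begin{proof}
Using $\hat u_j$ as a candidate in the minimum that defines $\Psi_j(y_j-\sigma_ja)$ gives
\[
\Psi_j(y_j-\sigma_ja)\le\beta_jQ_j(\hat u_j)+\tfrac12\|\xi_j-a\|^2=\Psi_j(y_j)-\ip a{\xi_j}+\tfrac12\|a\|^2 .
\]
Thus $e^{\ip a{\xi_j}}e^{-\Psi_j(y_j)}\le e^{\|a\|^2/2}e^{-\Psi_j(y_j-\sigma_ja)}$. Integrate over $y_j$.
\end{proof}

\begin{lemma}[The cascade]\label{lem:cascade}
Let $V=\sum_i(d_i+w_i)$. Then $\E\|y_0-s\|^2=O(\eta^2V)$.
\end{lemma}

\begin{proof}
For a center $a\in\R^N$, define
\[
G_j^a(u)=\tfrac12u^\top Au-\ip{z+\kappa_j\xi_j}u+\tfrac{\rho_j}2\|u-a\|^2,
\]
and let $P_j(a)$ be its minimizer over $\cK_j$. For fixed $A$, $z$ and $\xi_j$, the map $P_j$ is the proximal map of a closed convex function, so it is $1$-Lipschitz.

At $u=\hat u_j$, the gradient of $\beta_jQ_j(u)+\|y_j-u\|^2/(2\sigma_j^2)$ equals $\beta_j(\nabla Q_j(\hat u_j)-\kappa_j\xi_j)$, by \eqref{eq:params}. This is a positive multiple of $\nabla G_j^{y_{j+1}}(\hat u_j)$. By first-order optimality,
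\begin{equation}\label{eq:real}
\hat u_j=P_j(\hat u_{j+1}+\sigma_{j+1}\xi_{j+1}).
\end{equation}
We compare this with the same recursion without boxes, driven by the \emph{same} vectors $\xi_j$. Set $u_{J+1}=0$ and $a_j=u_{j+1}+\sigma_{j+1}\xi_{j+1}$, and let $u_j$ minimize $G_j^{a_j}$ over all of $\R^N$.

\paragraph{The recursion without boxes.}
Let $L_j=\rho_j(A+\rho_jI)^{-1}$. Since $As=z$ and $\rho_j\sigma_{j+1}=\kappa_{j+1}$,
\[
u_j-s=L_j(u_{j+1}-s)+(A+\rho_jI)^{-1}(\kappa_j\xi_j+\kappa_{j+1}\xi_{j+1}).
\]
All these matrices are functions of $A$, and $0\preceq L_j\preceq I$. Unrolling gives
\begin{equation}\label{eq:unroll}
u_j=(I-L_j\cdots L_J)A^{-1}z+e_j,\qquad e_j=\sum_{l=j}^Jf_{j,l}(A)\,\xi_l,
\end{equation}
for scalar functions with $0\le f_{j,l}(t)\le2\kappa_l/t$. Row $i$ of $f_{j,l}(A)$ therefore has squared norm at most $4\kappa_l^2w_iX_{ii}$, and $\sum_l4\kappa_l^2\le6\eta^2$. Row $i$ of the matrix multiplying $z$ has squared norm at most $w_iX_{ii}$.

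Apply Lemma~\ref{lem:score} to $\xi_j,\dots,\xi_J$ in turn, and then average over $z$. Conditioned on $D$, this shows that $e_{j,i}$ is $(6\eta^2w_iX_{ii})$-sub-Gaussian and that $u_{j,i}$ is $(7w_iX_{ii})$-sub-Gaussian. By Lemma~\ref{lem:dual}(a),
\begin{equation}\label{eq:moments}
\E\|e_0\|^2\le6\eta^2V,\qquad\E\big|u_{j,i}/\sqrt{w_i}\big|^{36}=O(1).
\end{equation}
Also $L_0\cdots L_J\preceq\rho_JA^{-1}$, so by the choice of $J$,
\[
\E\|L_0\cdots L_Js\|^2\le\rho_J^2\,\E\tr A^{-4}\le\rho_J^2\,\E\Big(\sum_iw_iX_{ii}\Big)^2=O\Big(\rho_J^2\Big(\sum_iw_i\Big)^2\Big)=O(\eta^2V).
\]
Together with \eqref{eq:unroll} and \eqref{eq:moments}, this gives $\E\|u_0-s\|^2=O(\eta^2V)$.

\paragraph{The effect of the boxes.}
Let $r_{j,i}=\max\{0,|u_{j,i}|/\sqrt{w_i}-R_j\}$. By \eqref{eq:moments},
\[
\E r_{j,i}^4=O(R_j^{-32})=O\big((\eta2^{-j})^8\big).
\]
Up to an additive constant, $G_j^{a_j}(u)=\frac12(u-u_j)^\top(A+\rho_jI)(u-u_j)$. Compare its minimizer $P_j(a_j)$ over $\cK_j$ with the point obtained by clipping $u_j$ to $\cK_j$. Since $M\preceq\diag(|D_i|+d_i)$ and $\rho_j\le1$, we get
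\[
\rho_j\|P_j(a_j)-u_j\|^2\le\sum_i(|D_i|+d_i+w_i)\,r_{j,i}^2 .
\]
By Cauchy--Schwarz and Lemma~\ref{lem:dual}(b), the right side has expectation $O((\eta2^{-j})^4V)$. Hence $\E\|P_j(a_j)-u_j\|^2=O(2^{-j}\eta^4V)$. By \eqref{eq:real} and the Lipschitz property of $P_j$,
\[
\|\hat u_j-u_j\|\le\|\hat u_{j+1}-u_{j+1}\|+\|P_j(a_j)-u_j\|.
\]
Summing over $j$ and applying Minkowski's inequality gives $\E\|\hat u_0-u_0\|^2=O(\eta^4V)$.

Finally, $y_0-s=(\hat u_0-u_0)+(u_0-s)+\eta\xi_0$, and $\E\|\xi_0\|^2\le N\le V$ by Lemma~\ref{lem:score}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
Privacy follows from Lemma~\ref{lem:priv} and the scaling in Step 1. For utility we now average over $w$ as well. We have $\E w_i\le d_i+3$ and $\E\max\{0,d_i-w_i\}\le1$. In particular, $\E V\le2\|B\|_1+3N$.

Write $\|v\|_d^2=\sum_id_iv_i^2$. Then $|v^\top Bv'|\le\|v\|_d\|v'\|_d$ for all $v,v'$, and $\E\|g\|_d^2=\|B\|_1$. Let $\bar x$ and $\bar g$ be $W^{-1/2}y_0$ and $g$ clipped to $[-R_0,R_0]^N$. We have three coordinatewise bounds:
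\begin{gather*}
|x_i-\bar x_i|\le\eta,\qquad\E(\bar g_i-g_i)^2\le\E g_i^{10}/R_0^8=O(\eta^2),\\
d_i(\bar x_i-\bar g_i)^2\le(y_{0,i}-s_i)^2+4R_0^2\max\{0,d_i-w_i\}.
\end{gather*}
The second holds because $g_i$ is $X_{ii}$-sub-Gaussian given $w$ and $D$. By Lemma~\ref{lem:cascade},
\[
\mathcal E:=\E\|x-g\|_d^2=O\big(\eta^2\|B\|_1+\eta^{-1/2}N\big).
\]
Since $x^\top Bx-g^\top Bg=(x-g)^\top B(x+g)$, it follows that
\[
\E|x^\top Bx-g^\top Bg|\le2\sqrt{\mathcal E\|B\|_1}+\mathcal E\le\eta\|B\|_1+2\mathcal E/\eta=O\big(\eta\|B\|_1+\eta^{-3/2}N\big).
\]
Lemma~\ref{lem:dual} and $\sqrt{w_i}\le\eta w_i+1/\eta$ give $\E[g^\top Bg]\ge\sdp(B)-O(\eta\|B\|_1+N/\eta)$. Therefore
\[
\E[x^\top Bx]\ge\sdp(B)-O\big(\eta\|B\|_1+\eta^{-3/2}N\big).
\]
Dividing by the scaling factor $\eps\eta^{5/2}/11$ proves the theorem.
\end{proof}

\section{Private Max-CSP at the SDP Ratio}\label{sec:csp}

We now prove Theorem~\ref{thm:main}. Hidden constants may depend on $k$ and $q$. It suffices to obtain the theorem with $O(\eta)m$ in place of $\eta m$, and with $1/\eta$ an integer. The utility claim is trivial when $m=0$.

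\subsection{Repairing an Approximate SDP Solution}

The following is a version of the robustness theorem of~\cite{RS09}.

\begin{lemma}\label{lem:repair}
Suppose that $X\succeq0$ and the distributions $\nu_C$ satisfy $\|X[I_C]-Y(\nu_C)\|_1\le\delta$ for every constraint $C$ of $\Phi$. Then $\SDP(\Phi)\ge\sum_C\E_{\nu_C}[P_C]-O(\delta)m$.
\end{lemma}

\begin{proof}
We may assume that $\delta>0$ is below a small constant and that every variable occurs in a constraint. Dividing $X$ by $X_{00}$ changes $\delta$ by a constant factor, so assume $X_{00}=1$.

Every assignment satisfies $\chi_{v,b}^2=1$ and $\chi_{v,b}\chi_{v,b'}=-1-\chi_{v,b}-\chi_{v,b'}$ for $b\ne b'$. Obtain $X'$ from $X$ by overwriting the diagonal block of each variable so that
\begin{equation}\label{eq:affine}
X'_{(v,b),(v,b)}=1,\qquad X'_{(v,b),(v,b')}=-X'_{00}-X'_{0,(v,b)}-X'_{0,(v,b')}\quad(b\neq b').
\end{equation}
Each $Y(\nu_C)$ satisfies these equations, so $X'-X$ is block diagonal with entries $O(\delta)$.

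Let $U=\E[\chi(x)\chi(x)^\top]$ for uniform $x$. It dominates the covariance matrix of $\chi(x)$, which is block diagonal with the same positive definite block for each variable. Hence $X''=(1-\theta)X'+\theta U\succeq0$ for $\theta=\lambda\delta$, where $\lambda$ is a large constant.

Fix $C$, and let $Z=\frac{1-\theta}\theta(X'[I_C]-Y(\nu_C))$. This matrix has zero diagonal, satisfies the second equation of \eqref{eq:affine}, and has entries $O(1/\lambda)$. The functions $1$, $\chi_{v,b}$ and $\chi_{v,b}\chi_{v',b'}$ (for $v<v'$) are linearly independent on $[q]^{S_C}$. So there is a function $\phi$ with $\E_a[\phi(a)\chi(a)\chi(a)^\top]=Z$ for uniform $a$, and with $\|\phi\|_\infty=O(1/\lambda)\le1$.

Then $1+\phi$ is the density of a distribution $\nu'_C$ with $Y(\nu_C')=U[I_C]+Z$. Therefore $X''[I_C]=Y((1-\theta)\nu_C+\theta\nu'_C)$. This is a feasible solution of value at least $\sum_C\E_{\nu_C}[P_C]-\theta m$.
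\end{proof}

\subsection{The Algorithm}

\begin{algorithm}[ht]
\caption{Private Max-CSP}\label{alg:csp}
\textbf{Input:} An instance $\Phi$, accuracy $\eta$, privacy budget $\eps$.
\begin{enumerate}[leftmargin=*,itemsep=2pt]
\item \textbf{(Initialization).} Set $T=\eta^{-6}$. For each constraint $C$, let $B_C^1$ be the zero matrix on $I_C$.
\item \textbf{(Multiplier updates).} For $t=1,\dots,T$:
\begin{enumerate}[itemsep=1pt]
\item Let $B^t=\sum_CB_C^t$, padding each term with zeros. Obtain $x^t\in\R^I$ from Algorithm~\ref{alg:quad} on $B^t$, with accuracy $\eta^2$ and privacy parameter $\eps\eta/(4Tk^2q^2)$.
\item For each $C$, let $a_C^t$ be the lexicographically first maximizer of $P_C(a)-\chi(a)^\top B_C^t\chi(a)$. Let $G_C^t=(x^t(x^t)^\top)[I_C]-\chi(a_C^t)\chi(a_C^t)^\top$.
\item Let $B_C^{t+1}$ be $B_C^t-\frac{\eta^3}2G_C^t$ with every entry clipped to $[-1/\eta,1/\eta]$.
\end{enumerate}
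\item \textbf{(Types).} Give each variable an independent uniform color in $[k^2/\eta]$. The type $\tau(v)$ of $v$ consists of its color and the numbers $x^t_{v,b}$ for all $t$ and $b$.
\item \textbf{(Output).} Choose a map $h$ from the set of all possible types to $[q]$ by the exponential mechanism, with score $\val_\Phi(h\circ\tau)$ and budget $\eps/4$. Return $h\circ\tau$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:csp}
Algorithm~\ref{alg:csp} is $(\eps/2)$-DP. Its expected value is at least
\[
\alpha_\Gamma\SDP(\Phi)-O(\eta m+\eta^{-15}n_\Phi/\eps).
\]
\end{lemma}

\begin{proof}
\emph{Privacy.} The matrix $B_C^t$ is determined by $C$ and $x^1,\dots,x^{t-1}$. Given those vectors, adding a constraint changes $B^t$ by at most $k^2q^2/\eta$ in $\|\cdot\|_1$. By Theorem~\ref{thm:quad}, each round is $\eps/(4T)$-DP. Composing these rounds with Step 4 gives $\eps/2$.

\emph{Utility.} Let $(X^*,\nu^*)$ be an optimal SDP solution. We have $\sdp(B^t)\ge\sum_C\ip{B_C^t}{Y(\nu_C^*)}$, $\|B^t\|_1=O(m/\eta)$ and $n(B^t)\le qn_\Phi$. The privacy parameter in Step 2 is $\Theta(\eps\eta^7)$. So Theorem~\ref{thm:quad} gives, conditioned on the earlier rounds,
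\[
\E[(x^t)^\top B^tx^t]\ge\sum_C\ip{B_C^t}{Y(\nu_C^*)}-\mathrm{Err},\qquad\mathrm{Err}=O(\eta m+\eta^{-15}n_\Phi/\eps).
\]
By the choice of $a_C^t$,
\[
P_C(a_C^t)-\chi(a_C^t)^\top B_C^t\chi(a_C^t)\ge\E_{\nu_C^*}[P_C]-\ip{B_C^t}{Y(\nu_C^*)}.
\]
Summing over $C$ and adding the two inequalities yields
\begin{equation}\label{eq:round}
\E\sum_C\big(P_C(a_C^t)+\ip{B_C^t}{G_C^t}\big)\ge\SDP(\Phi)-\mathrm{Err}.
\end{equation}

Next consider one entry $b_t$ of $B_C^t$ and the corresponding entry $g_t$ of $G_C^t$. Since $|x_i^t|\le\eta^{-1/2}$, we have $|g_t|\le2/\eta$. For any $b\in[-1/\eta,1/\eta]$,
\[
(b_{t+1}-b)^2\le(b_t-b)^2-\eta^3(b_t-b)g_t+\eta^4 .
\]
Summing over $t$ gives $\sum_t(b_t-b)g_t\le\eta^{-5}+\eta T=2\eta T$. Take $b=\pm1/\eta$ with sign opposite to $\sum_tg_t$, and sum over the entries.

To state the result, let $\bar X=\frac1T\sum_tx^t(x^t)^\top$, let $\nu_C$ be the empirical distribution of $a_C^1,\dots,a_C^T$, and let $\delta_C=\|\bar X[I_C]-Y(\nu_C)\|_1$. We have shown that $\frac1T\sum_t\ip{B_C^t}{G_C^t}\le-\delta_C/\eta+O(\eta)$. Averaging \eqref{eq:round} over $t$, we get
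\begin{equation}\label{eq:penalized}
\E\sum_C\big(\E_{\nu_C}[P_C]-\delta_C/\eta\big)\ge\SDP(\Phi)-O(\mathrm{Err}).
\end{equation}

Call $C$ \emph{good} if $\delta_C\le\eta$ and its variables have distinct colors. A constraint with $\delta_C>\eta$ contributes a negative term to \eqref{eq:penalized}. A constraint with a repeated color contributes at most one, and there are at most $\eta m$ such constraints in expectation. Hence
\[
\E\sum_{C\text{ good}}\E_{\nu_C}[P_C]\ge\SDP(\Phi)-O(\mathrm{Err}).
\]

Let $\tilde\Phi$ be the instance whose variables are the types and whose constraints are $(P_C,\tau(S_C))$ for good $C$. Its scopes have distinct entries, so it is an instance over $\Gamma$. The matrix $\bar X$ is the Gram matrix of the vectors $(x_i^t)_t/\sqrt T$, and the vector of the index $(v,b)$ depends only on $\tau(v)$ and $b$. So these vectors and the $\nu_C$ satisfy the hypothesis of Lemma~\ref{lem:repair} for $\tilde\Phi$, with $\delta=\eta$. Therefore
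\[
\E\max_h\val_\Phi(h\circ\tau)\ge\E\,\OPT(\tilde\Phi)\ge\alpha_\Gamma\,\E\,\SDP(\tilde\Phi)\ge\alpha_\Gamma\SDP(\Phi)-O(\mathrm{Err}).
\]

The score in Step 4 depends on the values of $h$ at no more than $n_\Phi$ types. The restriction of $h$ to those types is distributed as an exponential mechanism over at most $q^{n_\Phi}$ candidates. By Lemma~\ref{lem:em}, this step loses $O(n_\Phi/\eps)$.
\end{proof}

\subsection{Efficient Implementation}\label{sec:impl}

We use the following consequence of the analysis of hit-and-run for log-concave densities.

\begin{lemma}[\cite{LV06}]\label{lem:lv}
Let $\cK\subset\R^N$ be a convex body with a membership oracle. Suppose it contains the unit ball about a given point and lies in the concentric ball of radius $R$. Let $f$ be a convex function on $\cK$ with an evaluation oracle and $\sup f-\inf f\le\Lambda$. Then the density proportional to $e^{-f}$ on $\cK$ can be sampled within total variation distance $\zeta$ in time polynomial in $N$, $R$, $\Lambda$ and $\log(1/\zeta)$.
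\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first sample the output of Algorithm~\ref{alg:csp} to within total variation distance $\zeta$. Here ``polynomial'' refers to $n$, $m$, $\eps$, $1/\eps$ and $\log(1/\zeta)$, and ``negligible'' means at most $\zeta$ divided by a sufficiently large polynomial. The numbers of rounds and of possible types are constants, so only Algorithm~\ref{alg:quad} needs attention. Its weights $w$ are polynomially bounded except with negligible probability. Then $J$ is logarithmic, and all $\sigma_j$ and $R_j$ are polynomially bounded.

\emph{Sampling $D$.} The function $F_B$ is convex. On the unit ball about $(d_i+2)_i$ we have $M\succeq I$, so $F_B$ is polynomially bounded there. On the whole support,
\[
F_B(D)\ge\sum_i|D_i-B_{ii}|-\|B\|_1+\tr A^{-1}.
\]
Hence, for a polynomial $\Lambda$, the convex set $\{F_B\le\Lambda\}$ contains that ball, has polynomial radius, and carries all but negligible mass. Lemma~\ref{lem:lv} applies to it. On this set $A$ and $A^{-1}$ have polynomial norm.

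\emph{Sampling $y_j$.} The function $\Psi_j$ is a partial minimum of a jointly convex function, so it is convex. It can be evaluated by convex quadratic programming. By Lemma~\ref{lem:score}, $y_j=\hat u_j+\sigma_j\xi_j$ lies in a cube of polynomial side except with negligible probability, whatever the earlier samples were. On that cube $\Psi_j$ is polynomially bounded, so Lemma~\ref{lem:lv} applies again.

\emph{Precision.} On the regions above, $\Psi_j$ has a polynomial Lipschitz constant in each of $D$, $y_{j+1}$ and $y$. Keeping polynomially many bits of each sample therefore preserves $M\succ0$ and changes the later distributions negligibly. It also makes the probability of an ambiguous final rounding negligible.

\emph{Pure privacy.} Output a uniform assignment with probability $\eta$, and run the sampler otherwise. With an exact sampler, this mixture would be $(\eps/2)$-DP by Lemma~\ref{lem:csp}, and each output would have probability at least $\eta q^{-n}$. Take $\zeta=\min\{\eps,1\}\,\eta q^{-n}/8$. The actual probability of each output is then within a factor $e^{\eps/4}$ of the exact one, so the algorithm is $\eps$-DP. The expected value drops by at most $2\eta m$, and $\log(1/\zeta)=O(n+\log(1/\eta)+\log(1+1/\eps))$.
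\end{proof}

\section{Beating a Random Assignment at Every Budget}\label{sec:high}

We now prove Theorem~\ref{thm:high}, so let $\eps\le1$. In this section $d_v$ is the number of constraints that contain $v$, and $f=\val_\Phi$.

Write $f=\sum_Sf_S$ for the Efron--Stein decomposition under the uniform distribution~\cite[Chapter~8]{OD14}. The function $f_S$ depends only on $x_S$ and averages to zero in each coordinate of $S$. Distinct components are orthogonal, $f_\emptyset=\E f\ge\mu m$, and $f_S=0$ for $|S|>k$. Each constraint contributes to at most $2^k$ components. Each contribution is a signed sum of at most $2^k$ conditional expectations, which take values in $[0,1]\cap q^{-k}\mathbb Z$. In particular, a nonzero component has $\|f_S\|_\infty\ge q^{-k}$. Hence
\begin{equation}\label{eq:es}
\sum_{S\ni v}\|f_S\|_\infty\le4^kd_v,\qquad\E f_S^2\ge q^{-k}\|f_S\|_\infty^2\ge q^{-2k}\|f_S\|_\infty .
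\end{equation}

\subsection{Variables of Low Degree}

\begin{algorithm}[ht]
\caption{Local tilting}\label{alg:local}
\begin{enumerate}[leftmargin=*,itemsep=2pt]
\item \textbf{(Random restriction).} Put each variable in $U$ independently with probability $1/2$. Assign the variables outside $U$ uniformly.
\item \textbf{(Tilting).} For $v\in U$, let $h_v=\sum_{S:S\cap U=\{v\}}f_S$, which is now a function of $x_v$ alone. Let $\lambda_v=4^{-k}/(d_v+1/\eps)$. Independently for each $v\in U$, set $x_v=a$ with probability $(1+\lambda_vh_v(a))/q$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:local}
Algorithm~\ref{alg:local} is $\eps$-DP. For a constant $c_1=c_1(k,q)\in(0,1)$, its expected value is at least
\[
\E f+c_1\sum_v\frac{\sum_{S\ni v}\|f_S\|_\infty}{d_v+1/\eps}.
\]
\end{lemma}

\begin{proof}
We have $h_v=\E[f\mid x_{[n]\setminus U},x_v]-\E[f\mid x_{[n]\setminus U}]$. Each constraint containing $v$ contributes a number in $[-1,1]$ to $h_v$, and the others contribute zero. So $|\lambda_vh_v|\le4^{-k}$, and Step 2 defines a distribution.

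Adding a constraint changes $h_v$ and $d_v$ by at most one, and only for the at most $k$ variables in its scope. It therefore changes $\lambda_vh_v$ by at most $2\cdot4^{-k}\eps$. The total privacy loss is at most $k\cdot\frac83\cdot4^{-k}\eps\le\eps$.

For utility, fix $U$, and let $\E$ denote expectation over uniform $x$. The expected value of the output is
\[
\E f+\sum_{S:S\cap U\ne\emptyset}\E\Big[f_S\prod_{v\in S\cap U}\lambda_vh_v\Big].
\]
The terms with $|S\cap U|=1$ sum to $\sum_{v\in U}\lambda_v\E h_v^2$. In any other term, bound two factors by $|ab|\le(a^2+b^2)/2$ and the rest by one. The term is then at most $\frac12\|f_S\|_\infty\sum_{v\in S\cap U}\lambda_v^2\E h_v^2$ in absolute value. By \eqref{eq:es} and $4^kd_v\lambda_v\le1$, these terms total at most $\frac12\sum_{v\in U}\lambda_v\E h_v^2$.

So the gain over $\E f$ is at least $\frac12\sum_{v\in U}\lambda_v\sum_{S:S\cap U=\{v\}}\E f_S^2$. For $v\in S$, the event $S\cap U=\{v\}$ has probability at least $2^{-k}$. Averaging over $U$ and applying \eqref{eq:es} finishes the proof.
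\end{proof}

\subsection{Variables of High Degree}

Fix $\gamma\in(0,1)$. By Theorem~\ref{thm:main}, for a constant $K_\gamma$ and any budget $\eps'$, there is an $\eps'$-DP algorithm with expected value at least $\alpha_\Gamma\OPT-\gamma m-K_\gamma n_\Phi/\eps'$. Set
\[
n_0=\lceil k^2/\gamma\rceil,\quad\Lambda_0=\lceil K_\gamma(k+n_0)/\gamma\rceil,\quad\Lambda=\Lambda_0+\lceil ke^{2\Lambda_0}\rceil,\quad\Delta=\Lambda/\eps,\quad\eps'=\Lambda_0/\Delta .
\]
Call $v$ \emph{low} if $d_v<\Delta$. Let $\ell$ be the sum of $\|f_S\|_\infty$ over all $S$ that contain a low variable. Changing the values of low variables changes $f$ by at most $2\ell$.

\begin{algorithm}[ht]
\caption{Merging low-degree variables}\label{alg:global}
\begin{enumerate}[leftmargin=*,itemsep=2pt]
\item \textbf{(Hidden selection).} Keep each variable $v$ independently with probability $p_v=\min\{1,d_v/\Delta\}$.
\item \textbf{(Merging).} Hash the variables independently and uniformly to $n_0$ new dummy variables. In every constraint, replace each variable that was not kept by its dummy. Delete constraints with a repeated dummy. Call the result $\Phi^\circ$; its variable set consists of all of $[n]$ and the dummies.
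\item \textbf{(Output).} Run the algorithm above on $\Phi^\circ$ with budget $\eps'$. Return the values it gives to $[n]$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:global}
Algorithm~\ref{alg:global} is $\eps$-DP. If $m\ge\Delta$, its expected value is at least $\alpha_\Gamma\OPT(\Phi)-4\ell-3\gamma m$.
\end{lemma}

\begin{proof}
Fix the hash, and let $\Phi'$ be $\Phi$ with a constraint $C$ added. We pass from $\Phi$ to $\Phi'$ by first updating $p_v$ for each $v\in S_C$ in turn, and then adding $C$. The last step costs $\eps'$ in privacy.

An update changes $p_v$ by at most $1/\Delta$, and it changes nothing unless $d_v<\Delta$ in $\Phi$. In that case, switching whether $v$ is kept changes $\Phi^\circ$ by at most $2\Delta$ additions and removals. Let $a$ and $b$ be the probabilities of a fixed output when $v$ is kept and when it is not. By group privacy they are within a factor $e^{2\Delta\eps'}=e^{2\Lambda_0}$. So the update changes $p_va+(1-p_v)b$ by at most $e^{2\Lambda_0}\min\{a,b\}/\Delta$. The total privacy loss is at most $(\Lambda_0+ke^{2\Lambda_0})/\Delta\le\eps$.

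For utility, note that every variable that is not kept is low. Hence $\OPT(\Phi^\circ)$ is at least $\OPT(\Phi)-2\ell$ minus the number of deleted constraints, and that number has expectation at most $\gamma m$. For the same reason, the value of the output on $\Phi$ is at least its value on $\Phi^\circ$ minus $2\ell$. Finally, when $m\ge\Delta$,
\[
\E\,n_{\Phi^\circ}\le km/\Delta+n_0\le(k+n_0)m/\Delta,
\]
so $K_\gamma\E\,n_{\Phi^\circ}/\eps'\le\gamma m$. Adding up these losses gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Let $g=\alpha_\Gamma-\mu>0$, $\gamma=g\mu/14$, $c_2=c_1/(\Lambda+1)$ and $\theta=c_2\gamma/4$. Run Algorithm~\ref{alg:global} with probability $\theta\eps$, and Algorithm~\ref{alg:local} otherwise. This mixture is $\eps$-DP and runs in polynomial time. By Lemma~\ref{lem:local}, Algorithm~\ref{alg:local} has expected value at least $\E f+c_2\eps\ell$. Recall that $\E f\ge\mu m$ and $\mu m\le\OPT\le m$.

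\smallskip\noindent\textbf{Case I: $\ell>\gamma m$.} The expected value is at least
\[
(1-\theta\eps)(\mu+c_2\gamma\eps)m\ge(\mu+\theta\eps)m\ge(\mu+\theta\eps)\OPT .
\]

\noindent\textbf{Case II: $\ell\le\gamma m$ and $m\ge\Delta$.} By Lemma~\ref{lem:global}, Algorithm~\ref{alg:global} has expected value at least $\alpha_\Gamma\OPT-7\gamma m\ge(\mu+g/2)\OPT$. Algorithm~\ref{alg:local} has expected value at least $\mu\OPT$. The ratio is therefore at least $\mu+\theta\eps g/2$.

\smallskip\noindent\textbf{Case III: $\ell\le\gamma m$ and $m<\Delta$.} Every variable is low, so $\E f\ge\OPT-\ell\ge(1-g/14)\OPT$. Since $\mu+g\le1$, this is at least $(\mu+g/2)\OPT$. The ratio is at least $(1-\theta\eps)(\mu+g/2)\ge\mu+g/4$.

\smallskip In every case the ratio is at least $\mu+c\eps$ with $c=\theta g/2$.
\end{proof}

\section{Hardness Results}\label{sec:hardness}

Two obstacles limit the bounds above. The first is computational.

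\begin{theorem}[\cite{Rag08}; \cite{KKMO07} for Max-Cut]\label{thm:ugc}
Assume the UGC. For every $\Gamma$ and every $\eta>0$, it is NP-hard to approximate Max-CSP over $\Gamma$ with ratio $\alpha_\Gamma+\eta$.
\end{theorem}

The second is privacy itself. Part (i) below is due to~\cite{DLM26}. Part (ii) applies their argument to many blocks at once; see also~\cite[Remark~33]{EKK26} for Max-Cut. It shows that the term $n/\eps$ in Theorem~\ref{thm:main} has the right order.

\begin{proposition}\label{prop:lower}
Let $\Gamma$ be negation-closed or Max-Cut.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item No $\eps$-DP algorithm has ratio greater than $e^\eps\mu$.
\item For every $r>\mu$ there is $c>0$ such that the following holds for $\eps\le c$ and $n\ge1/c$. If an $\eps$-DP algorithm has expected value at least $r\cdot\OPT-a$ on all $n$-variable instances, then $a=\Omega(n/\eps)$.
\end{enumerate}
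\end{proposition}

\begin{proof}
Form $\lfloor n/b\rfloor$ disjoint blocks of $b$ variables. In each block, independently place $t$ copies of one random constraint. For a negation-closed language, $b$ is the arity and the negation pattern is uniform. For Max-Cut, the constraint is a uniform pair in the block. Any fixed assignment satisfies this random constraint with probability at most $\mu_b$, where $\mu_b=\mu$ in the first case and $\mu_b=\frac b{2(b-1)}$ in the second.

The instance is satisfiable, and $m=t\lfloor n/b\rfloor$. If the copies in one block are removed, the output is independent of that block's constraint. By group privacy, the expected value on the full instance is at most $e^{\eps t}\mu_bm$.

For (i), take $t=1$, and let $b\to\infty$ in the case of Max-Cut. For (ii), choose $b$ and $c\le1/b$ with $e^c\mu_b<r$, and take $t=\lfloor c/\eps\rfloor$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dich}]
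The uniform assignment and Theorem~\ref{thm:ugc} give $\mu\le r(\eps)\le\alpha_\Gamma$ for all $\eps$. If $\alpha_\Gamma>\mu$, the remaining bounds follow from Theorem~\ref{thm:high}, Proposition~\ref{prop:lower}(i) and Corollary~\ref{cor:low}.
\end{proof}

\section{Conclusion and Open Questions}

Under the UGC, a constant privacy budget brings polynomial-time algorithms arbitrarily close to their non-private limit on every Max-CSP. Any positive budget suffices to beat a random assignment, provided this is possible in polynomial time at all. Three questions remain.
\begin{itemize}
\item \textbf{Rate of Convergence:} We prove that the gap to $\alpha_\Gamma$ is $O(\eps^{-1/16})$. Is it exponentially small in $\eps$?
\item \textbf{Exact Ratio at a Finite Budget:} For Max-Cut, privacy is most costly at low degrees, where it is possible to beat $\GW$ without privacy. Is $\GW$ itself achievable in polynomial time for some constant $\eps$?
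\item \textbf{Running Time:} Algorithm~\ref{alg:quad} relies on general log-concave sampling. Can the same guarantee be obtained in nearly linear time?
\end{itemize}

\end{document}
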